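\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}

\theoremstyle{definition}
\newtheorem{Rem}{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The energies of Willmore tori in the $3$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By \cite{Br} the energy of a Willmore sphere in $S^3$ is a multiple of $4\pi$. Willmore tori take many other values. In this paper we show that these values can accumulate only at multiples of $4\pi$. The energy is a residue on the spectral curve, and we prove that this residue is constant along every convergent sequence of spectral data, even if the tori develop bubbles. To treat degenerating conformal types we show that closed Willmore surfaces in $\R^n$ of bounded energy and fixed topology never lose energy in necks. This removes the hypothesis on the residues from the energy identity of \cite{LR}.
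\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The Willmore energy of a closed surface is $\W=\int(H^2+1)dA$ in $S^3$ and $\W=\frac14\int|\vec H|^2dA$ in $\R^n$, where $\vec H$ is the trace of the second fundamental form $A$. Its critical points are called Willmore surfaces. Bryant \cite{Br} classified the Willmore spheres in $S^3$ and found that their energies lie in $4\pi\Z$. No comparable list exists for tori. Besides the minimal tori in $S^3$ there are the Hopf tori of Pinkall \cite{P}, the tori of Babich and Bobenko \cite{BaBob} and many more, see \cite{FPPS}. The smallest energy is $2\pi^2$ by Marques and Neves \cite{MN}, and Mondino and Nguyen \cite{MoNg} showed that this value is isolated. The {\L}ojasiewicz inequality of \cite{CFS} implies that the energy is eventually constant along a smoothly convergent sequence of Willmore tori. But from $8\pi$ on an energy bound no longer prevents bubbling or the degeneration of the conformal type.

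The behaviour of such sequences has been studied in every genus. If the conformal types stay in a compact set, Bernard and Rivi\`ere \cite{BR} proved the energy identity: the limit of the energies is accounted for by finitely many bubbles. For degenerating conformal types Laurain and Rivi\`ere \cite{LR} proved it under a decay condition on certain residues of the thin collars, and Martino \cite{Ma} proved it under a bound on the Morse index. Li, Wei and Yin \cite{LWY} expressed the energy lost in a collar in terms of a residue and illustrated the degeneration by an explicit family. Degenerating sequences with limit energy $8\pi$ are analysed in \cite{SSW}.

This leaves two questions, both open to our knowledge. The first is whether closed Willmore surfaces can actually lose energy in necks. The second is what remains of Bryant's quantization in genus one. They are related, since the energy of a neck is a continuous parameter. The main theorem of the paper answers the second question outside Bryant's values.

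\begin{The}\label{main}
Let $f_k:T^2\to S^3$ be Willmore immersions whose energies converge to a real number $w\notin4\pi\Z$. Then $\W(f_k)=w$ for all large $k$, and the conformal types of the $f_k$ stay in a compact subset of the moduli space.
\end{The}

The proof requires an answer to the first question, which we give for every topological type and codimension.

\begin{The}\label{identity}
Let $f_k:M\to\R^n$ be Willmore immersions of a closed surface with bounded energy. After passing to a subsequence there are finitely many mutually diverging sequences of similarities $\Psi^a_k$ of $\R^n$ and finite sets $S^a\subset\R^n$, such that $\Psi^a_k\circ f_k$ converges smoothly over compact subsets of $\R^n\setminus S^a$ to a proper, possibly disconnected Willmore immersion $f^a$ into $\R^n\setminus S^a$, and
$$\lim_{k\to\infty}\int|A_{f_k}|^2=\sum_a\int|A_{f^a}|^2,\qquad\lim_{k\to\infty}\W(f_k)=\sum_a\W(f^a).$$
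\end{The}

We call the $f^a$ the bubbles. Nothing is assumed about conformal types, residues or indices.

Our approach to Theorem \ref{main} uses the setting of Heller \cite{He}. She recognizes constant mean curvature tori among constrained Willmore tori by the structure of the spectral curve of \cite{B}. The involutions reduce the problem to $\CP^1$, where everything is determined by the two ends of the curve and by the Sym points. We also work on $\CP^1$, with a deformation of the spectral data. The deformation defines a $1$-form on the spectral curve which goes back to Krichever and was related to the Willmore energy by Schmidt \cite{S}. Its trace on $\CP^1$ has at most simple poles at the two ends, the residue is the derivative of the energy, and the Sym point is a zero. Thus the derivative vanishes. Since the holonomy is computed along loops, bubbles do not disturb this argument. It is carried out in Section \ref{sec:spectral}.

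In Section \ref{sec:degenerate} we prove Theorem \ref{identity} and then Theorem \ref{main}. The neck estimate is of three circles type, as in \cite{LiYin} and \cite{LWY}. The new point is to treat all sheets that cross a round annulus of $\R^n$ at once. The only way for a sheet to carry energy over many scales is to rotate slowly, and stretching the annulus lowers the energy of all rotating sheets simultaneously. On a closed Willmore surface this is impossible. As a corollary, a bound on the energy away from $4\pi\Z$ also bounds the spectral genus. We do not decide whether the energies really accumulate at some multiple of $4\pi$.

\section{Spectral curve for Willmore tori}\label{sec:spectral}

Let $f:\C/\Gamma\to S^3$ be a conformal immersion and $z=x+iy$. The conformal Gau\ss{} map $\xi$ assigns to each point the mean curvature sphere, viewed as a unit spacelike vector of $\R^{4,1}$. We extend the inner product bilinearly to $\C^5$. By \cite{Br}
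$$\la\xi_z,\xi_z\ra=0,\qquad\W(f)=2\int s\,dx\,dy,\qquad s=\la\xi_z,\xi_{\bar z}\ra,$$
and $f$ is Willmore if and only if $\xi_{z\bar z}=-s\xi$. The next theorem is of local nature.

\begin{The}[\cite{Br}]\label{bryant}
On a connected Willmore surface in $S^3$ the M\"obius invariant quartic differential $Q=\la\xi_{zz},\xi_{zz}\ra dz^4$ is holomorphic. If it vanishes identically, all mean curvature spheres have a common point.
\end{The}

In this section $f$ is a Willmore torus with $Q\neq0$. We rescale $z$ such that $Q=dz^4$. Write $(a\wedge b)(c)=\la a,c\ra b-\la b,c\ra a$. The connection $D=d-\xi\wedge d\xi$ is metric and $D\xi=0$. The associated family
$$\nabla^\lambda=D+\lambda^{-1}\xi\wedge\xi_z\,dz+\lambda\,\xi\wedge\xi_{\bar z}\,d\bar z,\qquad\lambda\in\C^*,$$
is flat, and $\nabla^1=d$ is trivial. Its holonomies $H_\gamma(\lambda)$, $\gamma\in\Gamma$, at a base point $x_0$ commute and satisfy
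\begin{equation}\label{symmetries}
H_\gamma(1)=1,\qquad H_\gamma(-\lambda)=RH_\gamma(\lambda)R,\qquad H_\gamma(\bar\lambda^{-1})=\overline{H_\gamma(\lambda)},
\end{equation}
where $R$ is the reflection in $\xi(x_0)^\perp$.

The spectral curve $\Sigma$ of \cite{B} and \cite{He} parametrizes the eigenlines of the holonomy of a rank $4$ family $\nabla^\mu$. For $\mu=\lambda^2$ its second exterior power is gauge equivalent to the sum of $\nabla^\lambda$ and a trivial line, see \cite[Section 2]{HHN}. The eigenvalues of the rank $4$ holonomy are of the form $\eta^{\pm1},\tilde\eta^{\pm1}$ by \cite[Lemma 1]{He}, so those of $H_\gamma$ are
\begin{equation}\label{eigenvalues}
1,\qquad(\eta\tilde\eta)^{\pm1},\qquad(\eta/\tilde\eta)^{\pm1}.
\end{equation}
It is convenient to work with the matrices $H_\gamma$, since they behave well when $\Sigma$ becomes singular. The behaviour at $\lambda=0$ is known in principle from \cite{Hi}, \cite{FPPS} and \cite{B}. We need a version that is uniform under bubbling and therefore include the proofs.

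\begin{Lem}\label{normalform}
Let $\zeta^2=\lambda$. There is a global frame in which
$$\nabla^\lambda=d+\zeta^{-1}\Lambda\,dz+\zeta B(\zeta).$$
Here $\Lambda$ is a fixed matrix with eigenvalues $0,\pm1,\pm i$, and $B$ is a polynomial in $\zeta$ whose coefficients are $1$-forms depending smoothly on a finite jet of $\xi$. The form $\beta=\tr(\Lambda B(0))$ is closed and its $(0,1)$-part is $-4s\,d\bar z$.
\end{Lem}
\begin{proof}
Put $e_1=\xi_z$, $e_2=D_ze_1=\xi_{zz}$ and $v=D_ze_2$. Differentiating $\la e_1,e_1\ra=0$ and $\la e_2,e_2\ra=1$ gives $\la e_1,e_2\ra=\la e_2,v\ra=0$ and $\la e_1,v\ra=-1$. Thus $e_3=v+\frac12\la v,v\ra e_1$ is null, $\la e_1,e_3\ra=-1$ and $\la e_2,e_3\ra=0$. Complete $e_1,e_2,e_3,\xi$ by an orthogonal vector $n$ with $\la n,n\ra=1$ to a frame of constant determinant. We have
$$D_ze_1=e_2,\quad D_ze_2\in e_3+\C e_1,\quad D_{\bar z}e_1=0,\quad D_{\bar z}e_2=-se_1,$$
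the last two by the Willmore equation. The connection form of $D$ in this frame is skew and annihilates $\xi$. Hence it equals
$$(e_2\wedge e_3+e_1\wedge y_1)\,dz+e_1\wedge y_2\,d\bar z$$
with $y_1,y_2\in\operatorname{span}(e_2,n)$ and $\la y_2,e_2\ra=s$. Further, $\xi_{\bar z}+se_3$ lies in $\operatorname{span}(e_1,e_2,n)$.

Now pass to the frame $\tilde e_1=\zeta^{-1}e_1$, $e_2$, $\tilde e_3=\zeta e_3$, $n$, $\xi$. Then $\nabla^\lambda$ has the stated form, with
$$\Lambda=e_2\wedge\tilde e_3+\xi\wedge\tilde e_1,\qquad B(0)=\tilde e_1\wedge y_1\,dz+(\tilde e_1\wedge y_2-s\,\xi\wedge\tilde e_3)\,d\bar z.$$
The matrix $\Lambda$ permutes $\tilde e_1,e_2,\tilde e_3,\xi$ cyclically and annihilates $n$. The $(0,1)$-part of $\beta$ follows from
$$\tr\big((a\wedge b)(c\wedge d)\big)=2\la a,d\ra\la b,c\ra-2\la a,c\ra\la b,d\ra.$$
Finally, the coefficient of $\zeta$ in the curvature shows that $dB(0)$ is a commutator with $\Lambda$. Thus $d\beta=0$.
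\end{proof}

Choose a positively oriented basis $\gamma_1,\gamma_2$ of $\Gamma$ enclosing an angle less than $\pi/4$, and put $\gamma_3=\gamma_1+\gamma_2$. Let $c_i$ be the closed geodesic through $x_0$ in the class $\gamma_i$, and $H_i=H_{\gamma_i}$.

\begin{Lem}\label{logarithm}
For some $r_0>0$ there are commuting matrices $X_1(\lambda),X_2(\lambda)$, holomorphic for $0<|\lambda|<r_0$, with the following properties.
\begin{enumerate}
\item $H_i=\exp X_i$ and $X_i=-\gamma_i\lambda^{-1}(\xi\wedge\xi_z)(x_0)+O(1)$.
\item The eigenvalues of $X_i$ are holomorphic functions of $\zeta$ of the form $p_i^t=-\gamma_it/\zeta+O(\zeta)$, $t\in\{0,\pm1,\pm i\}$.
\item $\Res_{\lambda=0}\tr(X_1dX_2)=2i\,\W(f)$.
\end{enumerate}
The radius $r_0$ and the error terms are uniform for a sequence of tori along which $\gamma_1,\gamma_2$ converge to a basis enclosing an angle less than $\pi/4$ and $\xi$ converges smoothly near $c_1\cup c_2\cup c_3$.
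\end{Lem}
\begin{proof}
We use Lemma \ref{normalform} and an eigenbasis $(\epsilon_t)$ of $\Lambda$, indexed by the eigenvalues. Call $\gamma_i$ good for $\zeta$ if
$$|\Re(\gamma_i(t'-t)/\zeta)|>\theta/|\zeta|\quad\text{for all }t\neq t'.$$
The arguments of the differences $t'-t$ are multiples of $\pi/4$, and the arguments of $\gamma_1,\gamma_2,\gamma_3$ are distinct modulo $\pi/4$. So for small $\theta>0$ at least two of the three vectors are good for each $\zeta\neq0$.

Let $\gamma_i$ be good. Parametrize $c_i$ by $\tau\in\R/\Z$ and let $B_i$ be the value of $B(\zeta)$ on its tangent vector. For periodic $u(\tau)$ without $\epsilon_t$-component, the line spanned by $\epsilon_t+u$ is parallel along $c_i$ if and only if
$$\dot u_{t'}+\frac{\gamma_i(t'-t)}{\zeta}u_{t'}=\zeta\Big(\big(B_i(\epsilon_t+u)\big)_t\,u_{t'}-\big(B_i(\epsilon_t+u)\big)_{t'}\Big),\qquad t'\neq t.$$
On periodic functions the operator on the left has an inverse of norm at most $|\zeta|/\theta$ in the supremum norm. For small $\zeta$ the contraction principle gives a solution $u=O(\zeta^2)$, holomorphic in $\zeta$. The holonomy acts on this line by $\exp p^t_i$, where
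\begin{equation}\label{expansion}
p_i^t=-\frac{\gamma_it}{\zeta}-\zeta\int_0^1\big(B_i(\epsilon_t+u)\big)_t\,d\tau=-\frac{\gamma_it}\zeta-\zeta\int_{c_i}B(0)_{tt}+O(\zeta^2).
\end{equation}
These five eigenvalues have distinct absolute values. As the holonomies commute, the five lines are eigenlines of all of them, and they do not depend on the choice of the good vector. Where all three vectors are good, $p_1^t+p_2^t-p_3^t$ lies in $2\pi i\Z$ and is $O(\zeta)$, so it vanishes. By the relation $p_3^t=p_1^t+p_2^t$ the functions $p_1^t,p_2^t$ therefore extend holomorphically to a punctured disc, where they satisfy (2).

Let $X_i$ act by $p_i^t$ on the eigenline with index $t$. In the frame of Lemma \ref{normalform} its matrix is $-\gamma_i\zeta^{-1}\Lambda+O(\zeta)$. Replacing $\zeta$ by $-\zeta$ changes the frame by a diagonal matrix that conjugates $\Lambda$ to $-\Lambda$. It thus only relabels the eigenlines and their logarithms, and $X_i$ is a function of $\lambda$ as an endomorphism of $\C^5$. When we return to the frame $e_1,e_2,e_3,n,\xi$, the term $\zeta^{-1}\Lambda$ becomes $\lambda^{-1}\xi\wedge\xi_z+e_2\wedge e_3$. The error becomes $O(\zeta^{-1})$, and being even in $\zeta$ it is $O(1)$. This proves (1). So far only the restriction of the connection to $c_1\cup c_2\cup c_3$ was used, which gives the uniformity.

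We have $\tr(X_1dX_2)=\sum_tp_1^t\,dp_2^t$, and the residue in $\lambda$ is half the residue in $\zeta$. By \eqref{expansion} and the bilinear relation for the closed forms $dz$ and $\beta$ it equals
$$\frac12\Big(\gamma_1\int_{c_2}\beta-\gamma_2\int_{c_1}\beta\Big)=\frac12\int dz\wedge\beta=4i\int s\,dx\,dy=2i\,\W(f).\qedhere$$
\end{proof}

\subsection{The deformation of the spectral data}
We now show that the energy is rigid as soon as the tori converge on the complement of finitely many points.

\begin{Pro}\label{rigid}
Let $f_k:\C/\Gamma_k\to S^3$ be conformal Willmore immersions with $Q=dz^4$. Suppose that $\Gamma_k$ converges to a lattice $\Gamma$, and that $f_k$ converges smoothly to an immersion on compact subsets of the complement of a finite subset of $\C/\Gamma$. Then $\W(f_k)$ is constant along a subsequence.
\end{Pro}
\begin{proof}
Choose $x_0$ such that $c_1,c_2,c_3$ avoid the finite set. After a convergent sequence of M\"obius transformations $\xi_k(x_0)$, and hence $R$, is independent of $k$. The holonomies $H_i$ of $f_k$ converge locally uniformly on $\C^*$. By Lemma \ref{logarithm} and Montel's theorem the matrices $\lambda X_i$ converge for $|\lambda|<r_0$ along a subsequence. The same holds at $\lambda=\infty$ for the logarithms $X_i'(\lambda)=\overline{X_i(\bar\lambda^{-1})}$.

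The limits satisfy (1) and (2) of Lemma \ref{logarithm}. In particular the limit of $X_1$ has nonzero residue, and the limits of $H_1$ and $H_2$ have multiple eigenvalues only on a discrete subset of $\C^*$. Fix $r<\min(r_0,1)$ such that this set avoids the circles $C_0=\{|\lambda|=r\}$ and $C_\infty=\{|\lambda|=1/r\}$.

First we construct a finite dimensional space containing the data of the $f_k$. Consider the Hilbert space of matrix valued functions $(X_i,H_i,X_i')_{i=1,2}$, where $\lambda X_i$ is holomorphic inside $C_0$, $H_i$ is holomorphic between the two circles, $\lambda^{-1}X_i'$ is holomorphic outside $C_\infty$ including $\infty$, and all boundary values are of Sobolev class $W^{2,2}$. The data of the $f_k$ converge in this space to a point $P$, and they solve the holomorphic equations
\begin{equation}\label{gluing}
H_i=\exp X_i\ \text{ on }C_0,\qquad H_i=\exp X_i'\ \text{ on }C_\infty.
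\end{equation}
At $P$ the differential of $\exp$ is invertible along both circles, since $H_i$ has simple eigenvalues there. Thus the linearization of \eqref{gluing} is a linear Riemann--Hilbert problem on $\CP^1$ with invertible coefficients, and is Fredholm. By Lyapunov--Schmidt reduction the solutions near $P$ form a finite dimensional complex analytic set. Let $\mathcal A$ be the analytic subset given by the further equations
\begin{equation}\label{conditions}
[H_1,H_2]=0,\quad H_i(1)=1,\quad H_i(-\lambda)=RH_i(\lambda)R,\quad\tr N_1^2=0,\quad N_2\in\C N_1,
\end{equation}
where $N_i$ is the coefficient of $\lambda^{-1}$ in $X_i$, together with the last two equations for the coefficients of $\lambda$ in $X_i'$. We shrink $\mathcal A$ such that $N_1$ and its counterpart at $\infty$ do not vanish, and such that $H_1,H_2$ have simple eigenvalues on both circles. By \eqref{symmetries} and Lemma \ref{logarithm} the data of $f_k$ lie in $\mathcal A$ for large $k$, and the holomorphic function
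$$F=\Res_{\lambda=0}\tr(X_1dX_2)$$
takes the value $2i\,\W(f_k)$ on them. It remains to show that $F$ is constant near $P$. Since $\mathcal A$ has finitely many irreducible components at $P$, each with connected and dense regular part, it suffices to show that $F$ is constant along every holomorphic disc in $\mathcal A$.

Let $\delta$ denote the derivative along such a disc. On the product of the disc and the annulus consider the holomorphic $2$-form
$$\Omega=\tfrac12\tr\big(H_1^{-1}dH_1\wedge dH_2\,H_2^{-1}+dH_1\,H_1^{-1}\wedge H_2^{-1}dH_2\big),$$
which is familiar from \cite{AMM}. Contraction with $\delta$ gives a holomorphic $1$-form $\omega$ on the annulus. Along $C_0$ the matrices $X_1,X_2$ are locally diagonal in a common eigenbasis of $H_1,H_2$, with entries $p_i^t$. We claim that there
\begin{equation}\label{forms}
\Omega=\sum_tdp_1^t\wedge dp_2^t=\tr(dX_1\wedge dX_2).
\end{equation}
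Let $\alpha$ be the Maurer--Cartan form of the eigenbasis. The two outer expressions differ from the middle one by combinations of the forms $\alpha_{tt'}\wedge\alpha_{t't}$, $t\neq t'$. With $a_i=\exp(p_i^{t'}-p_i^t)$ the coefficients are
$$\tfrac12(a_1-1)(1-a_2)+\tfrac12(a_1^{-1}-1)(1-a_2^{-1})\quad\text{and}\quad(p_1^{t'}-p_1^t)(p_2^t-p_2^{t'}),$$
respectively. Both are symmetric in $t,t'$, so these terms cancel and \eqref{forms} follows. Therefore $\omega$ extends meromorphically to the inside of $C_0$ by
$$\omega=\tr(\delta X_1\,dX_2-\delta X_2\,dX_1),$$
and integration by parts gives $\Res_0\omega=\delta F$. Likewise it extends to the outside of $C_\infty$.

The coefficient of $\lambda^{-3}d\lambda$ in $\omega$ is $\tr(\delta N_2N_1-\delta N_1N_2)$, which vanishes by the last two equations of \eqref{conditions}. By the third equation $\omega$ is invariant under $\lambda\mapsto-\lambda$, so there is no term $\lambda^{-2}d\lambda$. The same holds at $\infty$. Thus $\omega$ is a $1$-form on $\CP^1$ with at most simple poles at $0$ and $\infty$, i.e.,
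$$\omega=\delta F\,\frac{d\lambda}{\lambda}.$$
At the Sym point $\lambda=1$ we have $\delta H_1=\delta H_2=0$, and hence $\omega$ vanishes there. This shows $\delta F=0$.
\end{proof}

\section{The Degenerate Case}\label{sec:degenerate}
To apply Proposition \ref{rigid} we must control the conformal type and the size of $Q$. For this we work in $\R^n$ and recall three facts. The first is the $\varepsilon$-regularity theorem.

\begin{The}[\cite{KS}, Theorems 2.10 and 3.5]\label{regularity}
There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Let $f$ be a Willmore immersion into $\R^n$ such that $f^{-1}(B_r(y))$ is relatively compact and $\delta^2=\int_{f^{-1}(B_r(y))}|A|^2\leq\varepsilon_0$. Then $|\nabla^lA|\leq C_l\,\delta\,r^{-1-l}$ on $f^{-1}(B_{r/2}(y))$ for all $l\geq0$.
\end{The}

The second is a consequence of the monotonicity formula of Simon \cite{Si}. For a point $p\in\R^n$ write $x=f-p$, and let $x^\perp$ be its normal part. A closed surface with $\W(f)\leq E$ satisfies, for all $p$ and $r$,
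\begin{equation}\label{simon}
\operatorname{Area}\big(f^{-1}(B_r(p))\big)\leq CEr^2,\qquad\int\frac{|x^\perp|^2}{|x|^4}\,dA\leq E.
\end{equation}
The third is that proper immersions with local bounds on the area and on all $\nabla^lA$ converge smoothly over compact sets after passing to a subsequence, see \cite{Bre}.

For a fixed centre $p$ and $j\in\Z$ we define
$$e(j)=\int_{j\leq\log|x|\leq j+1}\Big(|A|^2+\frac{|x^\perp|^2}{|x|^4}\Big)dA.$$
From now on $s$ denotes $\log|x|$.

\begin{Lem}\label{sheets}
Let $f$ be a Willmore immersion which is proper over $\{|s|<J+2\}$, $J\in\mathbb N$, and satisfies the area bound in \eqref{simon}. If $\delta^2=\sum_{|j|\leq J+1}e(j)$ is small in terms of $E$, $J$ and $n$, then the part of $f$ over $\{|s|\leq J\}$ is a disjoint union of cylinders of the form
\begin{equation}\label{graph}
x=\exp(s)\,\frac{u(\theta)+h(s,\theta)}{\sqrt{1+|h(s,\theta)|^2}},\qquad\theta\in\R/2\pi m\Z.
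\end{equation}
Here $u$ parametrizes the unit circle of a linear plane by arc length, $h$ is orthogonal to this plane, and $\|h\|_{C^l}\leq C(l,E,J,n)\,\delta$. The sum of the multiplicities $m$ is at most $CE$.
\end{Lem}
\begin{proof}
Theorem \ref{regularity} gives $|\nabla^lA|\leq C\delta$ on a slightly larger annulus. As $|d(x^\perp)|\leq C|A||x|$, the $L^2$-bound on $x^\perp$ improves to $|x^\perp|\leq C\delta$. So $|x|$ has no critical points and every component is a cylinder crossing the annulus almost radially. By the area bound its level curves, and hence its intrinsic diameter, have bounded length. Therefore the tangent plane varies by at most $C\delta$ along it. Take the linear plane parallel to the tangent plane at a point with $s=0$. The component of $x$ orthogonal to this plane is $O(\delta)$, and $(s,u)$ is a proper local diffeomorphism onto $[-J,J]\times S^1$, hence a finite covering. The estimates for $h$ follow from those for $A$, and the bound on the multiplicities from the area bound.
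\end{proof}

The next proposition is the only place where it is essential that the Willmore surface is closed.

\begin{Pro}\label{neck}
For given $E$ and $n$ there exist $\varepsilon>0$ and $\ell\in\mathbb N$ with the following property. If $f$ is a closed Willmore surface in $\R^n$ with $\W(f)\leq E$ and $e(j)\leq\varepsilon$ for $|j|\leq\ell$, then
$$e(0)\leq\tfrac12\max_{|j|\leq\ell}e(j).$$
\end{Pro}
\begin{proof}
Otherwise there are closed Willmore surfaces $f_k$ with $\delta_k^2=e_k(0)>0$, $\delta_k\to0$ and $e_k(j)\leq2\delta_k^2$ for $|j|\leq k$. We apply Lemma \ref{sheets} for every $J$, always with the planes chosen at $s=0$. Along a subsequence the number of cylinders and their multiplicities are constant and the planes converge. On each cylinder $h_k/\delta_k$ converges in $C^\infty_{loc}$ to a function $v$ on $\R\times\R/2\pi m\Z$. In the following $\sum$ denotes the sum over the cylinders.

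Up to terms of third order in $\|h\|_{C^2}$ the surface \eqref{graph} satisfies
$$|\vec H|^2dA=|h_{ss}+2h_s+h+h_{\theta\theta}|^2ds\,d\theta,\qquad\frac{|x^\perp|^2}{|x|^4}\,dA=|h_s|^2ds\,d\theta,$$
and $|A|^2$ is the squared norm of the Euclidean Hessian of the height function $\exp(s)h$. The Willmore equation linearizes to the biharmonic equation for the height function. Hence the Fourier coefficient $v_\nu(s)$ of $v$ with frequency $\nu\in\frac1m\Z$ solves
$$\big((\partial_s-1)^2-\nu^2\big)\big((\partial_s+1)^2-\nu^2\big)v_\nu=0.$$
All characteristic roots $\pm1\pm\nu$ are real, and $0$ is a root only for $|\nu|=1$. Since $\int_j^{j+1}\!\int|v_s|^2\leq2$ for all $j\in\Z$, we obtain
$$v=a(\theta)+s\,b(\theta),$$
where $a$ and $b$ are linear combinations of $\cos\theta$ and $\sin\theta$ with vector coefficients.

Now let $\chi$ be a smooth function with $\chi=0$ for $s\leq0$ and $\chi=1$ for $s\geq1$, and vary the closed surface by
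$$f_{k,t}=p+\exp(t\chi(s))\,(f_k-p).$$
The part $s\leq0$ is fixed and the part $s\geq1$ is dilated, so their energies do not change. In between, the new surface is given by \eqref{graph} with the same function $h_k$ and with the factor $\exp(s)$ replaced by $\exp(\sigma)$, $\sigma=s+t\chi(s)$. Its energy density is a smooth function of $t$, $s$ and the $2$-jet of $h_k$ whose Taylor expansion in this jet starts with the quadratic term above, written in the variable $\sigma$. Divide the equation $\frac{d}{dt}\W(f_{k,t})|_{t=0}=0$ by $\delta_k^2$ and let $k\to\infty$. Using $v+v_{\theta\theta}=0$, $v_\sigma=b/\sigma'$ and $v_{\sigma\sigma}=-\sigma''b/\sigma'^3$ we get
\begin{align*}
0&=\frac14\sum\int|b|^2d\theta\;\frac{d}{dt}\Big|_{t=0}\int_0^1\Big(\frac2{\sigma'}-\frac{\sigma''}{\sigma'^3}\Big)^2\sigma'\,ds\\
&=-\sum\int|b|^2d\theta\int_0^1(\chi'+\chi'')\,ds=-\sum\int|b|^2d\theta.
\end{align*}
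So $b=0$ on every cylinder. Then $v_s=0$ and $\exp(s)v$ is a linear function on the plane. This implies $e_k(0)/\delta_k^2\to0$, contradicting the definition of $\delta_k$.
\end{proof}

We may assume $\varepsilon\leq\varepsilon_0/3$. By scaling and iteration, if $e(j)\leq\varepsilon$ for $j_0\leq j\leq j_1$, then
\begin{equation}\label{decay}
e(j)\leq\varepsilon\,2^{-\lfloor d/\ell\rfloor},\qquad d=\min(j-j_0,\,j_1-j).
\end{equation}

\subsection{The decomposition into bubbles}
Given \eqref{decay}, Theorem \ref{identity} follows from the usual extraction of bubbles. We pass to subsequences without further mention.

\begin{proof}[Proof of Theorem \ref{identity}]
Let $\W(f_k)\leq E$ and let $\nu_k$ be the push forward of $|A|^2dA$ to $\R^n$. Its mass $4\W(f_k)-4\pi\chi(M)$ is bounded. A frame is a sequence of similarities $y\mapsto(y-p_k)/r_k$. In any frame the measures converge vaguely to some $\nu$. Let $S$ be the finite set of atoms of $\nu$ of mass at least $\varepsilon_0$. By Theorem \ref{regularity} and \eqref{simon} the immersions converge smoothly over $\R^n\setminus S$ to a proper Willmore immersion, the bubble of this frame.

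We start with a frame in which the image of $f_k$ contains the origin and has diameter $1$. Put $\varepsilon_1=\varepsilon/2$. Suppose a frame has been chosen, and work in its coordinates. For $y\in S$ with mass $\kappa$ choose $\varrho>0$ with $\nu(\bar B_{2\varrho}(y))<\kappa+\varepsilon_1/4$. Let $\bar B_{r_k}(p_k)$ be a closed ball of least radius with
$$\nu_k\big(B_\varrho(y)\setminus\bar B_{r_k}(p_k)\big)\leq\varepsilon_1.$$
Then $p_k\to y$ and $0<r_k\to0$. This defines a new frame. Its atoms have mass at most $\kappa-\varepsilon_1/2$, for otherwise a ball of radius $r_k/2$ would satisfy the same condition. So the construction stops after finitely many generations.

Each new frame is separated from its predecessor by the annulus $r_k\leq|\cdot-p_k|\leq\varrho/2$, which has $\nu_k$-measure at most $\varepsilon/2$. Define $e_k(j)$ with centre $p_k$. By \eqref{simon} there are at most $2E/\varepsilon$ indices $j$ in this annulus with $e_k(j)>\varepsilon$. We may assume that their distances from each other and from the two ends of the annulus are either constant or tend to infinity. For every cluster of such indices that diverges from both ends we add the frame with centre $p_k$ and the corresponding scale. For these frames $S\subset\{0\}$, and we take $S=\{0\}$.

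We have found finitely many mutually diverging frames. For large $T$ define the body of a frame as the ball of radius $\exp(T)$ in its coordinates, with the balls of radius $\exp(-T)$ around the points of $S$ removed. For large $k$ the bodies are disjoint. The rest of the surface lies over finitely many annuli, the necks. There is $T_0$, independent of $T$, such that $e_k(j)\leq\varepsilon$ holds on each neck and on $T-T_0$ further indices beyond each of its ends. Thus \eqref{decay} gives
\begin{equation}\label{necksum}
\sum_{\text{necks}}\ \sum_j\sqrt{e_k(j)}\leq C\,2^{-T/(2\ell)}
\end{equation}
with $C$ independent of $T$ and $k$. On the bodies the immersions converge smoothly. Letting first $k\to\infty$ and then $T\to\infty$ proves the identity for $\int|A|^2$. The identity for $\W$ follows in the same way, since $|\vec H|^2\leq2|A|^2$.
\end{proof}

For the rest of the paper $n=3$.

\begin{Lem}\label{quantized}
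Let $g$ be a bubble of a sequence of Willmore tori in $\R^3$. If its quartic differential vanishes identically, then $\W(g)\in4\pi\Z$.
\end{Lem}
\begin{proof}
It suffices to treat a connected component. It is proper in $\R^3\setminus S$, has $\int|A|^2<\infty$ and inherits \eqref{simon}. By Theorem \ref{bryant} its mean curvature spheres have a common point $p$. If $p=\infty$, then $\W(g)=0$. Otherwise $\vec H=-4x^\perp/|x|^2$, and the vector field $Y=x/|x|^2$ satisfies
$$\operatorname{div}_gY=\frac{2|x^\perp|^2}{|x|^4}=\frac18|\vec H|^2,\qquad\vec H\cdot Y=-\frac14|\vec H|^2.$$
We apply the divergence theorem over $\{r<|x|<r'\}$. The points of $S\setminus\{p\}$ do not contribute, because $Y$ is bounded near them and the area bound holds. We obtain
$$\frac14\int_{r<|x|<r'}|\vec H|^2dA=2\big(\phi(r)-\phi(r')\big),$$
where $\phi(r)$ is the outward flux of $Y$ through $\{|x|=r\}$. Since $\sum_je(j)<\infty$, Lemma \ref{sheets} shows that the distance of $\phi(r)$ to $2\pi\Z$ tends to zero for $r\to0$ and for $r\to\infty$.
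\end{proof}

The last ingredient is the compactness theorem for converging conformal types, which we state for tori.

\begin{The}[\cite{BR}]\label{compactness}
Let $f_k:\C/\Gamma_k\to S^3$ be conformal Willmore immersions of bounded energy, and let $\Gamma_k$ converge to a lattice $\Gamma$. After passing to a subsequence and composing with M\"obius transformations, $f_k$ converges smoothly to an immersion on compact subsets of the complement of a finite subset of $\C/\Gamma$.
\end{The}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that every subsequence has a further subsequence along which the conformal types converge and the energy is constant. Project $f_k$ stereographically to $\R^3$ and apply Theorem \ref{identity}. As $w\notin4\pi\Z$, Lemma \ref{quantized} yields a bubble whose quartic differential does not vanish on some closed disc. Hence $Q_k\neq0$ for large $k$, and $|Q_k|^{1/2}$ is a flat metric on the torus in the conformal class of $f_k$. By smooth convergence to the bubble this flat torus contains an embedded geodesic disc of fixed radius. So its injectivity radius is bounded from below.

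Next we bound its area $\int|Q_k|^{1/2}$. Fix $T$ in the proof of Theorem \ref{identity}. The bodies contribute a bounded amount, by smooth convergence and the M\"obius invariance of $Q$. With respect to the induced metric we have
$$|Q|\leq C\big(|A|^4+|\nabla A|^2+|A||\nabla^2A|\big).$$
By Theorem \ref{regularity} and the area bound in \eqref{simon}, the part of a neck with index $j$ contributes at most $C(e_k(j-1)+e_k(j)+e_k(j+1))^{1/2}$. The sum of these terms is bounded by \eqref{necksum}.

Flat tori with bounded area and injectivity radius bounded from below form a precompact family. Thus we can write the domain of $f_k$ as $\C/\Gamma_k$ with $Q_k=dz^4$ such that $\Gamma_k$ converges to a lattice along a subsequence. In particular the conformal types converge. By Theorem \ref{compactness} the hypotheses of Proposition \ref{rigid} hold after M\"obius transformations, and the energy is constant along a subsequence.
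\end{proof}

\begin{Cor}\label{spectrum}
Let $I\subset\R\setminus4\pi\Z$ be compact. Only finitely many numbers in $I$ are energies of Willmore tori in $S^3$. In particular the set of all energies is countable, and the energy $2\pi^2d$ of a $d$-fold cover of the Clifford torus is isolated in it for every $d\geq1$.
\end{Cor}
\begin{proof}
Infinitely many distinct values would accumulate at a point of $I$, contradicting Theorem \ref{main}. The number $2\pi^2d$ is not in $4\pi\Z$, as $\pi$ is irrational.
\end{proof}

\begin{Cor}
If the conformal types of a sequence of Willmore tori in $S^3$ with bounded energy diverge, then the distance of their energies to $4\pi\Z$ tends to zero.
\end{Cor}
\begin{proof}
Otherwise Theorem \ref{main} applies to a subsequence.
\end{proof}

\begin{Cor}
For $I$ as in Corollary \ref{spectrum}, the Willmore tori in $S^3$ with energy in $I$ have bounded spectral genus.
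\end{Cor}
\begin{proof}
Suppose the genus tends to infinity along a sequence. By the proof of Theorem \ref{main} we may assume that we are in the situation of Proposition \ref{rigid}. The curve $\Sigma$ covers the $\mu$-sphere with at most four sheets, so it suffices to bound the number of branch values. By \eqref{eigenvalues} and Lemma \ref{logarithm}(2) the eigenvalues $\eta,\tilde\eta$ are locally holomorphic for $0<|\lambda|<r_0$, and there is no branching in this region or in its mirror image at $\infty$. At any other branch value in $\C^*$ two eigenvalues of the rank $4$ holonomy along $\gamma_1$ coincide. By \eqref{eigenvalues} the discriminant of $H_1$ then vanishes. These discriminants converge locally uniformly on $\C^*$ to a function that is not identically zero. By Hurwitz's theorem they have a bounded number of zeros in the remaining compact annulus.
\end{proof}

\begin{Rem}
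The proof does not apply at the values $w\in4\pi\Z$. There the quartic differential may vanish on all bubbles, and the radius $r_0$ of Lemma \ref{logarithm} is no longer under control.
\end{Rem}

\end{document}
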